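# A Peter–Weyl theorem for totally positive quantum groups of all classical types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ip decomposed the regular representation of $GL_q^+(2,\mathbb R)$, the quantum double of the rank-one positive Borel group. We prove the corresponding theorem in every rank, for types $A,B,C,D$. The proof treats the multiplicative unitary of the Borel group as a scattering system and derives asymptotic completeness from the pentagon equation.

## 1. Results

Let $\mathbb B$ be the totally positive quantum Borel group with parameter $\hbar\in\mathbb R^\times$ (§2.3), and let $\mathbb D$ be its quantum double. Up to an extra Cartan factor, $\mathbb D$ quantizes the totally positive semigroup $G^+$. In type $A_1$ it is $GL_q^+(2,\mathbb R)$.

**Previous work.**

- In rank one, Ip [Ip] proved the following decomposition, whose $\mathfrak{sl}_2$ version was announced by Ponsot and Teschner [PT] (see also [Ma, §6.5]):
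$$L^2(GL_q^+(2,\mathbb R))\simeq\int^\oplus_{\mathbb R}\int^\oplus_{\mathbb R_+}\mathcal P_{\lambda,s}\otimes\mathcal P_{\lambda,-s}\,|S_b(Q+2\mathrm i\lambda)|^2\,d\lambda\,ds .$$
- In higher rank, $\mathbb B$ was constructed as a locally compact quantum group by De Commer, Schrader, Shapiro and Voigt [DSSV] in type $A$, and by De Commer, Janssens and Malfait [DJM] in all classical types. The Plancherel problem is left open in [DSSV]. I recall a type $A$ Peter–Weyl theorem being announced by Ip, Schrader and Shapiro, but I know of no published proof.
- For the positive representations of Frenkel and Ip [FI], closure under tensor products [SS] and strong irreducibility [IT] are known in type $A$. Both are left open in the other types in [IT].

Let $\mathfrak a$ be the Euclidean space of the root system and $\mathfrak a_+$ the open dominant chamber. The *principal series* $\pi_{\lambda,\zeta}$ of $\mathbb D$, with $\lambda,\zeta\in\mathfrak a$, is obtained by inducing unitary characters of a Borel subgroup and diagonalizing the commuting Cartan action. It acts on a fixed Hilbert space $\mathcal P$ by formula (12) below. The parameter $\zeta$ is a twist by a character, like $s$ above.

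**Theorem A.** *Take any classical root system and any $\hbar\neq0$.*

1. *Under the left and right regular representations,*
$$L^2(\mathbb D)\simeq\int^\oplus_{\mathfrak a}\int^\oplus_{\mathfrak a_+}\pi_{\lambda,\zeta}\boxtimes\overline{\pi_{\lambda,\zeta}}\;d\lambda\,d\zeta .$$
2. *This identifies the group von Neumann algebra of $\mathbb D$ with $L^\infty(\mathfrak a_+\times\mathfrak a)\,\bar\otimes\,B(\mathcal P)$, which is of type I. Off a null set of $\mathfrak a_+\times\mathfrak a$, the $\pi_{\lambda,\zeta}$ are irreducible and pairwise inequivalent.*
3. *For almost every pair of parameters in $\mathfrak a_+\times\mathfrak a$, the tensor product $\pi_{\lambda,\zeta}\otimes\pi_{\lambda',\zeta'}$ is a direct integral of principal series representations.*

To my knowledge, part 1 and the description of the group von Neumann algebra are new in every rank at least two. The irreducibility and tensor product statements are new outside type $A$.

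The analytic core is the next theorem. In rank one it corresponds to Kashaev's diagonalization of the quantum Dehn twist [Ka]. Let $W$ be the multiplicative unitary of $\mathbb B$, and let $h,\hat h$ be the Cartan generators of $\mathbb B$ and of its dual. Numerical subscripts on these operators denote tensor legs.

**Theorem B.** *Put $\Gamma=e^{\mathrm i(h_1,\hat h_2)}$. The strong limit $\Omega=\lim_{n\to\infty}\Gamma^{-n}W^n$ exists, and*
$$\Omega^*\Omega=1,\qquad \Omega\Omega^*=1_{\mathfrak a_+}(h_1+\hat h_2),\qquad \Omega W=\Gamma\Omega .$$

**Scope.** The proofs use only properties (B1)–(B3) below, so they apply to any exceptional type in which those hold. As in [Ip], Theorem A is a unitary equivalence, so $d\lambda$ may be replaced by any equivalent measure. I do not compute the dual Haar weight in this decomposition. I also do not match the induced representations, in coordinates, with the operators of [FI].

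## 2. Preliminaries

### 2.1 Weyl systems

For self-adjoint $A,B$, write $\{A,B\}=c$ if $e^{\mathrm itA}Be^{-\mathrm itA}=B+ct$ for all real $t$. A *Weyl system* is a finite family with pairwise scalar brackets. Its real linear combinations are self-adjoint, and the bracket is bilinear and antisymmetric.

For $\mathfrak a$-valued commuting tuples, $\{p,x\}=1$ means $\{(\xi,p),(\eta,x)\}=(\xi,\eta)$. The symbol $\boxplus$ denotes the form sum, and $\|A\psi\|=\infty$ when $\psi\notin D(A)$.

If $\{A,B\}$ is a scalar, then
$$\|e^{(A+B)/2}\psi\|^2\le\|e^A\psi\|\,\|e^B\psi\|.\tag{1}$$
Indeed, on entire vectors $e^{A+B}$ equals $e^Ae^B$ times a phase, so (1) is the Cauchy–Schwarz inequality. For $\psi\in D(e^A)\cap D(e^B)$, the entire vectors $e^{-\epsilon A^2}e^{-\epsilon B^2}\psi$ converge to $\psi$ in both graph norms.

Suppose $\{A,x\}=-s\le0$, and let $F$ be bounded and holomorphic on the closed strip $0\le\operatorname{Im}x\le s$. On $D(e^{A})$ and $D(e^{-A})$ respectively,
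$$e^AF(x)=F(x+\mathrm is)e^A,\qquad e^{-A}F(x)^*=F(x+\mathrm is)^*e^{-A}.\tag{2}$$
This follows by continuing $e^{\mathrm itA}F(x)\psi=F(x-st)e^{\mathrm itA}\psi$, and its analogue for $F(x)^*$, analytically in $t$.

### 2.2 The quantum dilogarithm

For $\theta>0$, Faddeev's function is
$$\varphi_\theta(x)=\exp\Big(\frac14\int_{\mathbb R+\mathrm i0}\frac{e^{-\mathrm ixt}}{\sinh(\pi t)\sinh(\theta t/2)}\frac{dt}{t}\Big).$$
We use the following standard facts [Wo, DSSV]. The function $\varphi=\varphi_\theta$ is unimodular on $\mathbb R$ and tends to $1$ at $-\infty$. It is holomorphic with $0<|\varphi|\le1$ on $0\le\operatorname{Im}x\le\theta/2$. Finally,
$$\{A,x\}=\theta\quad\Longrightarrow\quad\varphi(x)^*e^A\varphi(x)=e^A\boxplus e^{A+x}.\tag{3}$$
By (2), if $-\theta/2\le\{A,x\}\le0$, then
$$\|e^A\varphi(x)\psi\|\le\|e^A\psi\|,\qquad\|e^{-A}\varphi(x)^*\psi\|\le\|e^{-A}\psi\|.\tag{4}$$

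Write $\varphi(x)=\exp(\mathrm i\int_{-\infty}^xf)$. Differentiate the defining integral three times, take the Fourier transform, and integrate twice. This gives
$$f(x)=\frac1\theta\int_{\mathbb R}\frac{\pi}{2\theta}\operatorname{sech}^2\Big(\frac{\pi t}{\theta}\Big)\log(1+e^{x-t})\,dt .$$
So $f$ is positive and increasing, $f(x)\ge x/\theta$, and $f(x)\le Ce^{\epsilon x}$ for small $\epsilon>0$.

For $0\le s\le\pi/3$, the number $\log(1+e^{x+\mathrm is})$ has real part at least $\frac12\log(1+e^x)$ and modulus at most $2\log(1+e^x)$. Hence
$$|\varphi(x+\mathrm is)|\le e^{-sf(x)/2},\qquad|f(x+\mathrm is)|\le2f(x).\tag{5}$$
With $m=(f+f^4)^{1/2}$ we also have
$$|\varphi(x)-1|\le C(1+x^2)^{-1}m(x).\tag{6}$$
For $x\ge0$ this follows from the growth of $f$. For $x\le0$, use $\int_{-\infty}^xf\le f(x)^{1/2}\int_{-\infty}^xf^{1/2}$.

### 2.3 The quantum Borel group

Complex conjugation reverses the sign of $\hbar$, so assume $\hbar>0$. Scale $\mathfrak a$ so that the Gram matrix of the simple roots $\alpha_i$ is $\pi\hbar$ times the symmetrized Cartan matrix. Put $\theta_i=|\alpha_i|^2$.

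To a word $\mathbf j=(j_1,\dots,j_\ell)$, [DJM, §1] attaches a Weyl system $w^{\mathbf j}_1,\dots,w^{\mathbf j}_\ell$ on $L^2(\mathbb R^\ell)$, the logarithms of the Feigin variables. It also attaches a commuting tuple $d$. They satisfy
$$\{w^{\mathbf j}_a,w^{\mathbf j}_b\}=(\alpha_{j_a},\alpha_{j_b})\quad(a>b),\qquad\{(\xi,d),w^{\mathbf j}_a\}=(\xi,\alpha_{j_a}).\tag{7}$$
Let $N(\mathbf j)$ be the von Neumann algebra generated by the $w^{\mathbf j}_a$, and put $e_i=\boxplus_{j_a=i}\exp w^{\mathbf j}_a$.

We use the following results of [DJM, §§4–7]. In classical type, the longest Weyl group element $w_0$ has a reduced word $\mathbf i=(i_1,\dots,i_\ell)$ with these properties.

- **(B1)** The $e_i$ generate $N=N(\mathbf i)$.
- **(B2)** For each $i$ there are a reduced word $\mathbf j(i)$ for $w_0$ beginning with $i$ and an isomorphism $N(\mathbf j(i))\cong N$ preserving all the $e_k$.
- **(B3)** The crossed product $M=\mathfrak a\ltimes N$ for the action $\operatorname{Ad}e^{\mathrm i(\xi,d)}$ is a locally compact quantum group $\mathbb B=(M,\Delta)$. On the generators described below,
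$$\Delta(K_i)=K_i\otimes K_i,\qquad\Delta(E_i)=E_i\otimes1\boxplus K_i\otimes E_i.$$

Call $\mathbf i$ and the words $\mathbf j(i)$ *charts*. We regard all the $w^{\mathbf j}_a$ as operators on the Hilbert space $\mathcal F$ of $N$. By (B1) the action is determined by its effect on the $e_i$, so (7) holds in every chart with the same $d$.

We realize $M$ on $\mathcal H=L^2(\mathfrak a)\otimes\mathcal F$. Let $h,\hat h$ be momentum and position on $L^2(\mathfrak a)$, so $\{h,\hat h\}=1$. In any chart, $M$ is generated by $h$ and the operators
$$v^{\mathbf j}_a=w^{\mathbf j}_a+(\alpha_{j_a},h+\hat h).$$
The generators in (B3) are $K_i=e^{(\alpha_i,h)}$ and $E_i=\boxplus_{j_a=i}\exp v^{\mathbf j}_a$.

Let $\rho$ be half the sum of the positive roots.

**Lemma 1.** *For each chart there are $c_a>0$ such that $\sum_ac_a\alpha_{j_a}=2\rho$ and $\mathsf c^{\mathbf j}=\sum_ac_aw_a^{\mathbf j}$ is affiliated with the centre of $N$.*

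*Proof.* Put $\rho_0=\rho$ and $\rho_a=s_{j_a}\rho_{a-1}=\rho_{a-1}-c_a\alpha_{j_a}$. Since $\mathbf j$ is a reduced word for $w_0$, we have $c_a>0$ and $\rho_\ell=-\rho$. By (7),
$$\{\mathsf c^{\mathbf j},w^{\mathbf j}_b\}=\big((\rho_b+\rho)-(\rho-\rho_{b-1}),\alpha_{j_b}\big)=(\rho_b+\rho_{b-1},\alpha_{j_b})=0.\qquad\square$$

## 3. The multiplicative unitary

On $\mathcal H\otimes\mathcal H$ define
$$p=\tfrac12(h_1+\hat h_2),\qquad z=\tfrac12(h_1-\hat h_2),\qquad x=\hat h_1-\hat h_2-h_2,$$
$$y_a=w_a^{\mathbf i}\otimes1-1\otimes w_1^{\mathbf j(i_a)},\qquad x_a=(\alpha_{i_a},x)+y_a .$$
Then $\{p,x\}=1$. The operators $z$ and $y_a$ commute with $p$ and $x$, and $z$ commutes with each $y_a$. The $y_a$ need not commute with one another.

Write $\varphi_a=\varphi_{\theta_{i_a}}$ and put
$$\Gamma=e^{\mathrm i(h_1,\hat h_2)}=e^{\mathrm i|p|^2-\mathrm i|z|^2},\qquad\Theta=\varphi_1(x_1)\cdots\varphi_\ell(x_\ell),\qquad U=\Gamma\Theta.$$
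Thus $U$ is one step of free motion combined with kicks from soft walls.

Put $g_\xi=e^{\mathrm i(\xi,h)}$ and $\hat g_\xi=e^{\mathrm i(\xi,\hat h)}$. Conjugation by $g_\xi\otimes1$ or by $1\otimes\hat g_\xi$ replaces $x$ by $x+\xi$. Therefore
$$\operatorname{Ad}(g_\xi\otimes1)U=\operatorname{Ad}(1\otimes\hat g_\xi)U,\qquad \operatorname{Ad}(g_{\tau\rho}\otimes1)U\to\Gamma\ \text{ strongly as }\tau\to-\infty.\tag{8}$$

The idea of implementing $\Delta$ by means of (B2) is from [DJM, §§4, 9], which builds on work of Berenstein and Ip. We prove the version we need.

**Proposition 2.** *The unitary $U$ satisfies $U_{23}U_{12}=U_{12}U_{13}U_{23}$. There is a faithful normal representation of the dual algebra $\hat M$ on $\mathcal H$ under which $W\in M\bar\otimes\hat M$ becomes $U$. In this representation $\hat h$ is affiliated with $\hat M$.*

*Proof. Step 1: $U$ implements $\Delta$.* Put
$$A_a=v_a^{\mathbf i}\otimes1,\qquad B_b^{\mathbf j}=\Gamma^*(1\otimes v_b^{\mathbf j})\Gamma=(\alpha_{j_b},h_1)+1\otimes v^{\mathbf j}_b.$$
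In every chart, $\Gamma^*(1\otimes E_k)\Gamma=K_k\otimes E_k=\boxplus_{j_b=k}\exp B^{\mathbf j}_b$.

Fix $a$ and take $\mathbf j=\mathbf j(i_a)$. Then $x_a=A_a-B_1^{\mathbf j}$. By (7), $x_a$ commutes with $A_b$ for $b<a$ and with $B_b^{\mathbf j}$ for $b>1$, while $\{B_1^{\mathbf j},x_a\}=\theta_{i_a}$. By (3), conjugation by $\varphi_a(x_a)^*$ therefore sends
$$\Big(\boxplus_{b<a,\ i_b=k}e^{A_b}\Big)\boxplus K_k\otimes E_k$$
to the same expression with $b\le a$.

By induction, $U^*(1\otimes E_k)U=\Delta(E_k)$. Also $U^*h_2U=h_1+h_2$, because $h_1+h_2$ commutes with every $x_a$. Hence $U^*(1\otimes\,\cdot\,)U=\Delta$ on $M$.

*Step 2: $U$ is a corepresentation.* We have $U\in M\bar\otimes B(\mathcal H)$. By Step 1 and coassociativity,
$$V=(\Delta\otimes\mathrm{id})(U)\,U_{23}^*U_{13}^*$$
commutes with $1\otimes1\otimes M$.

The operator $\mathsf c^{\mathbf i}+(2\rho,\hat h)=\sum_ac_av^{\mathbf i}_a-(2\rho,h)$ is affiliated with $M$. By Lemma 1, its unitary group acts on the second leg of $U$ in the same way as $\hat g_{2\tau\rho}$. Conjugate the third leg of $V$ by this group and let $\tau\to-\infty$. By (8),
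$$V=(\Delta\otimes\mathrm{id})(\Gamma)\,\Gamma_{23}^*\Gamma_{13}^*=1.$$
Together with Step 1, this gives the pentagon equation.

*Step 3: comparison with $W$.* Applying Step 1 to the first leg of $W$ gives $W_{23}U_{12}W_{23}^*=U_{12}W_{13}$. By Fell absorption, the right side is equivalent to a multiple of $W$. So the corepresentations $U$ and $W$ are quasi-equivalent, which gives the representation of $\hat M$. Finally, (8) shows that $\Gamma\in M\bar\otimes\hat M$, so $\hat h$ is affiliated with $\hat M$. $\square$

## 4. Bounds along orbits

Adjoin two spectator legs, numbered $0$ and $3$. Thus $U=U_{12}$ now acts on
$$\mathcal H^{\otimes4}=L^2(\mathfrak a)\otimes\mathcal N.$$
Here $p,x$ act on the first factor, and $z,y_a$ act on $\mathcal N$. Write $\psi_n=U^n\psi$ for $n\ge0$.

Call $\xi\in\mathfrak a_+$ *small* if $(\xi,\alpha_i)<\min(\theta_i/2,\pi/3)$ for all $i$.

**Lemma 3.** *There is a dense set $\mathcal D$ of vectors $\psi$ such that $\sup_n\|e^{\pm(\xi,p)}\psi_n\|<\infty$ for every small $\xi$.*

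*Proof.* Let $\Sigma$ denote the flip, and put
$$T=U_{01}U_{02}U_{10}^*\Sigma_{01},\qquad\hat T=U_{23}^*U_{13}^*U_{32}\Sigma_{23}.$$
We claim that $U_{12}$, $T$ and $\hat T$ commute pairwise. Write $[abc]$ for the relation $U_{bc}U_{ab}=U_{ab}U_{ac}U_{bc}$.

Relations $[012]$ and $[102]$ give
$$U_{12}T=U_{01}U_{02}U_{12}U_{02}U_{10}^*\Sigma_{01}=U_{01}U_{02}U_{10}^*U_{02}\Sigma_{01}=TU_{12}.$$
Relations $[123]$ and $[132]$ give
$$U_{12}\hat T=U_{23}^*U_{12}U_{32}\Sigma_{23}=U_{23}^*U_{13}^*U_{32}U_{13}\Sigma_{23}=\hat TU_{12}.$$
Put $S=\Sigma_{01}\Sigma_{23}$. Relations $[023]$, $[103]$, $[013]$, $[032]$, used in that order, give
$$\begin{aligned}T\hat T&=U_{01}U_{02}U_{23}^*U_{10}^*U_{03}^*U_{32}S\\
&=U_{23}^*U_{01}U_{02}U_{03}U_{10}^*U_{03}^*U_{32}S\\
&=U_{23}^*U_{01}U_{13}^*U_{02}U_{32}U_{10}^*S\\
&=U_{23}^*U_{13}^*U_{01}U_{03}U_{02}U_{32}U_{10}^*S\\
&=U_{23}^*U_{13}^*U_{32}U_{01}U_{03}U_{10}^*S=\hat TT.\end{aligned}$$

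Let $\delta_k=(\xi,d_k)$ on leg $k$. These operators commute with $\Gamma$, and $\{\delta_1,x_a\}=-\{\delta_2,x_a\}=(\xi,\alpha_{i_a})$. By (4), $U_{12}$ does not increase $\|e^{\delta_2}\cdot\|$, and $U_{12}^*$ does not increase $\|e^{\delta_1}\cdot\|$. Applying this to each factor of $T$ and $\hat T$, with the legs relabelled, gives
$$\|e^{\delta_1}T\Psi\|\le\|e^{\delta_0}\Psi\|,\qquad\|e^{\delta_2}\hat T\Psi\|\le\|e^{\delta_3}\Psi\|.$$

Take $\Psi$ with bounded spectral support for $d_0$ and $d_3$, and put $\psi=T\hat T\Psi$. Neither $U$ nor $\hat T$ acts on leg $0$, and neither $U$ nor $T$ acts on leg $3$. The commutation relations therefore give
$$\|e^{\delta_1}\psi_n\|\le\|e^{\delta_0}\Psi\|,\qquad\|e^{\delta_2}\psi_n\|\le\|e^{\delta_3}\Psi\|.$$

The commuting tuples $d_1-p$ and $d_2+p$ commute with $U$, $d_1$ and $d_2$. Apply their joint spectral projections, for bounded sets, to the vectors $\psi$. The resulting vectors form the required dense set. $\square$

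Let $\psi_{n,a}=\varphi_{a+1}(x_{a+1})\cdots\varphi_\ell(x_\ell)\psi_n$. Thus $\psi_{n,\ell}=\psi_n$ and $\psi_{n+1}=\Gamma\psi_{n,0}$. Let $f_a,m_a$ be the functions of §2.2 attached to $\varphi_a$.

**Lemma 4.** *For $\psi\in\mathcal D$, we have $\sum_{n,a}\|m_a(x_a)\psi_{n,a}\|^2<\infty$.*

*Proof.* Fix a small $\xi$. Put $P=(\xi,p)$, $s=(\xi,\alpha_{i_a})$ and $r_a=|\varphi_a(x_a+\mathrm is)|$. By (2), every $\psi_{n,a}$ lies in $D(e^{P})\cap D(e^{-P})$, and
$$\|e^{P}\psi_{n,a-1}\|^2-\|e^{P}\psi_{n,a}\|^2=\|(r_a^{-2}-1)^{1/2}e^{P}\psi_{n,a}\|^2,$$
$$\|e^{-P}\psi_{n,a}\|^2-\|e^{-P}\psi_{n,a-1}\|^2=\|(1-r_a^2)^{1/2}e^{-P}\psi_{n,a}\|^2.$$
Since $\Gamma$ commutes with $P$, the left sides telescope. By Lemma 3, both right sides are summable over $n$ and $a$.

Take $F(t)=(f_a+f_a^4)(t)\,e^{-\epsilon t^2}$ with $0<\epsilon\le1$. By (2),
$$\langle\psi_{n,a},F(x_a)\psi_{n,a}\rangle=\langle e^P\psi_{n,a},F(x_a+\mathrm is)e^{-P}\psi_{n,a}\rangle .$$
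By (5), uniformly in $\epsilon$,
$$|F(x_a+\mathrm is)|\le C\sinh\big(sf_a(x_a)/2\big)\le C(r_a^{-1}-r_a)=C(r_a^{-2}-1)^{1/2}(1-r_a^2)^{1/2}.$$
Apply Cauchy–Schwarz, sum over $n$ and $a$, and let $\epsilon\to0$. $\square$

**Lemma 5.** *The vectors of $\mathcal N$ that lie in $\bigcap_aD(e^{\epsilon|y_a|})$ for some $\epsilon>0$ are dense. Put $\mathsf Y=\boxplus_ay_a^2$ and*
$$\Pi=1_{[0,R]}(|p|)\,1_{[0,R']}(\mathsf Y).$$
*For every $\psi$ and $\varepsilon>0$ there are $R,R'$ with $\sup_n\|(1-\Pi)\psi_n\|<\varepsilon$.*

*Proof.* Lemma 3 gives $\sup_n\|1_{|p|>R}\psi_n\|\to0$ as $R\to\infty$ for $\psi\in\mathcal D$. By density, this holds for all $\psi$.

It likewise suffices to treat the $\mathsf Y$ cutoff on a total set of vectors. Take $\psi=\phi_0\otimes\nu$, where $\phi_0$ has bounded momentum support. Take $\nu$ in the domains of all $\exp(\pm w^{\mathbf i}_a)$ on legs $1$ and $2$, with bounded spectral support for each $\mathsf c^{\mathbf j}$ on leg $2$. Such $\nu$ are dense, because the $\mathsf c^{\mathbf j}$ are central.

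Fix $R$. Call an operator $A$ *tame* if $\sup_n\|e^{\epsilon A}1_{|p|\le R}\psi_n\|<\infty$ for some $\epsilon>0$. By (1), the tame elements in the span of a Weyl system form a convex cone.

*Leg 1.* Take $\xi$ small and $\epsilon$ sufficiently small. The operator $A=\pm\epsilon\, w_b^{\mathbf i}\otimes1-(\xi,p)$ commutes with $\Gamma$ and satisfies the hypothesis of (4) for every $x_a$. So $\|e^A\psi_n\|$ is nonincreasing, and $\pm w_b^{\mathbf i}\otimes1$ is tame.

*Leg 2.* Define $\mu_i\in\mathfrak a$ by $(\mu_i,\alpha_i)=0$ and $(\mu_i,\alpha_k)=(\alpha_i,\alpha_k)$ for $k\ne i$. Consider the quadratic form of $e^{(\mu_i,p)}(1\otimes e_i)$. It is $\Gamma$-invariant, and in every chart it equals
$$\sum_{j_b=i}\|e^{L_b/2}\,\cdot\,\|^2,\qquad L_b=(\mu_i,p)+1\otimes w_b^{\mathbf j}.$$
In the chart $\mathbf j(i_a)$, the bracket $\{L_b,x_a\}$ equals $-\theta_i$ if $i_a=i$ and $b>1$, and equals $0$ otherwise. By (4), no factor of $U$ increases the form. Hence $1\otimes w_b^{\mathbf j}$ is tame for every $b$ and every chart.

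The operator $-1\otimes\mathsf c^{\mathbf j}$ is tame because it commutes with $U$. By Lemma 1,
$$-c_1w_1^{\mathbf j}=-\mathsf c^{\mathbf j}+\sum_{b>1}c_bw_b^{\mathbf j},$$
so $-1\otimes w^{\mathbf j}_1$ is tame too.

Thus every $\pm y_a$ is tame. Taking $n=0$ proves the density assertion, so $\mathsf Y$ is well defined. Moreover $\sup_n\|\mathsf Y^{1/2}1_{|p|\le R}\psi_n\|<\infty$, and Chebyshev's inequality finishes the proof. $\square$

## 5. Proof of Theorem B

We use Kato's smoothness method and Cook's method [RS]. Momenta near the walls of the chamber are handled by antisymmetrization.

Let $\mathfrak W$ be the Weyl group, and let $\mathcal A$ be the projection onto $\mathfrak W$-antisymmetric functions in $L^2(\mathfrak a)$. The operators $\mathcal A$, $\Pi$ and $\Gamma$ commute.

**Lemma 6.** *If $\phi=\mathcal A\Pi\phi$, then*
$$\sum_n\|(1+x_a^2)^{-1}\Gamma^n\phi\|^2\le C_{R,R'}\|\phi\|^2.$$

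*Proof.* Put $\alpha=\alpha_{i_a}$ and $y=y_a/|\alpha|$. Let $k$ and $t$ be the components of $p$ and $x$ along $\alpha$. Then $x_a=|\alpha|\,e^{\mathrm iky}te^{-\mathrm iky}$. Also $\Gamma$ is $e^{\mathrm ik^2}$ times a unitary commuting with $k$ and $x_a$.

View $\phi$ as a vector-valued function of $k$. It is odd, it is supported in $[-R,R]$, and $\|y\phi(k)\|\le C\|\phi(k)\|$. The $n$-th term of the sum equals $\int(1+|\alpha|^2t^2)^{-2}\|\phi_n(t)\|^2dt$, where by oddness
$$\phi_n(t)=\sqrt{2/\pi}\int_0^Re^{\mathrm ink^2}\sin\big(k(t-y)\big)\phi(k)\,dk .$$
Substitute $E=k^2$ and apply Bessel's inequality on finitely many intervals of length $2\pi$. Since $|\sin(k\sigma)/k|\le|\sigma|$, this gives
$$\sum_n\|\phi_n(t)\|^2\le C\int_0^{R^2}\|(t-y)\phi(\sqrt E)\|^2dE\le C'(1+t^2)\|\phi\|^2 .$$
The remaining integral in $t$ converges. $\square$

We also need a fact about free motion. Let $\tilde x$ be any commuting tuple that commutes with $z$ and satisfies $\{p,\tilde x\}=1$. Then
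$$\Gamma^{-n}\tilde x\,\Gamma^n=\tilde x-2np=-2n\,e^{\mathrm i|\tilde x|^2/4n}\,p\,e^{-\mathrm i|\tilde x|^2/4n}.$$
Hence
$$\Gamma^{-n}1_{-\mathfrak a_+}(\tilde x)\Gamma^n\to1_{\mathfrak a_+}(p)\quad\text{strongly}.\tag{9}$$

**Existence of $\Omega$.** Let $\psi\in\mathcal D$. For $n<n'$,
$$\Gamma^{-n'}\psi_{n'}-\Gamma^{-n}\psi_n=\sum_{j=n}^{n'-1}\sum_a\Gamma^{-j}\big(\varphi_a(x_a)-1\big)\psi_{j,a}.$$
Pair this with a unit vector $\phi=\mathcal A\Pi\phi$. By (6), Lemma 6 and Cauchy–Schwarz, the modulus of the result is at most
$$C\Big(\sum_{j\ge n}\sum_a\|m_a(x_a)\psi_{j,a}\|^2\Big)^{1/2}.$$
This tends to $0$ by Lemma 4, uniformly in $\phi$. So $\mathcal A\Pi\Gamma^{-n}\psi_n$ converges for all $R,R'$. By Lemma 5, $\mathcal A\Gamma^{-n}\psi_n$ converges to some vector $\phi_\infty$.

Lemma 4 and (6) also give $\psi_{n,a}-\psi_n\to0$. Since $m_a$ is positive and increasing, it follows that $1_{x_a\ge-L}\psi_n\to0$ for each $L$. By Lemma 5, the spectral measures of $y_a$ in the vectors $\psi_n$ are tight.

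Now $(\alpha_{i_a},x)=x_a-y_a$ is a difference of commuting operators, and every simple root occurs in $\mathbf i$. Therefore
$$(1-\chi)\psi_n\to0,\qquad\text{where }\chi=1_{-\mathfrak a_+}(x).$$
Since $\chi\mathcal A\chi=|\mathfrak W|^{-1}\chi$, we get $\psi_n-|\mathfrak W|\,\chi\mathcal A\psi_n\to0$. By (9),
$$\Gamma^{-n}\psi_n\to|\mathfrak W|\,1_{\mathfrak a_+}(p)\phi_\infty .$$
By density, $\Omega=\lim\Gamma^{-n}U^n$ exists. It is an isometry whose range lies in that of $1_{\mathfrak a_+}(p)$.

**The range of $\Omega$.** Take $\phi=\phi_0\otimes\nu$. Here $\phi_0$ has Fourier transform in $C_c^\infty(\mathfrak a_+)$, and $\nu$ is as in the first assertion of Lemma 5.

By non-stationary phase, there is $c>0$ such that $\|1_{(\alpha_i,x)>-2cn}\Gamma^n\phi\|=O(n^{-2})$ for all $i$. The norms $\|1_{y_a>cn}\nu\|$ decay exponentially, and so does $\sup_{t\le-cn}|\varphi_a(t)-1|$. Hence
$$\sum_n\|(\Theta-1)\Gamma^n\phi\|\le\sum_{n,a}\|(\varphi_a(x_a)-1)\Gamma^n\phi\|<\infty .$$
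So $U^{-n}\Gamma^n\phi$ converges, and $\Omega$ maps its limit to $\phi$. Such $\phi$ are total in the range of $1_{\mathfrak a_+}(p)$. Thus $\Omega\Omega^*=1_{\mathfrak a_+}(p)$.

The relation $\Omega U=\Gamma\Omega$ is immediate from the definition of $\Omega$. All these statements concern bounded strong limits in $M\bar\otimes\hat M$. By Proposition 2 they hold for $W$. $\square$

## 6. The double and its principal series

Let $H=L^2(M)$, and let $J,\hat J$ be the modular conjugations of $M,\hat M$. Put $u=\hat JJ$, whose square is a scalar. Define
$$\hat W=W_{21}^*,\qquad W'=\operatorname{Ad}(1\otimes u)W\in M\bar\otimes\hat M',\qquad\hat W'=\operatorname{Ad}(1\otimes u)\hat W\in\hat M\bar\otimes M'.$$
By [KV], for $b\in M$,
$$W^*(1\otimes b)W=\Delta(b),\qquad W'(1\otimes b)W'^*=\Delta^{\rm op}(b),\qquad(\mathrm{id}\otimes\hat\Delta)W=W_{13}W_{12}.$$
The same identities hold with hatted and unhatted objects exchanged. Consequently,
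$$\begin{aligned}W_{12}^*\hat W_{02}W_{12}&=\hat W_{02}\hat W_{01},&W_{12}\hat W'_{02}W_{12}^*&=\hat W_{01}\hat W'_{02},\\
W_{12}W_{01}W_{12}^*&=W_{01}W_{02},&W_{12}^*W'_{01}W_{12}&=W_{02}W'_{01}.\end{aligned}\tag{10}$$

### The regular representations

The double has $L^\infty(\mathbb D)=M\bar\otimes\hat M$, with coproduct
$$(\mathrm{id}\otimes\operatorname{Ad}(\Sigma W)\otimes\mathrm{id})(\Delta\otimes\hat\Delta).$$
We write a representation $X_{13}Y_{23}$ of $\mathbb D$ as a pair $(X,Y)$ of corepresentations of $M$ and $\hat M$. From now on, leg $0$ is the quantum group leg of either corepresentation.

We use the formulas of Baaj and Vaes [BV], recalled in [Ip, §7]. Put $Z=W\cdot(u\otimes u)W^*(u\otimes u)^*$, a product of commuting unitaries. The left regular representation on $H\otimes H$ is $(W_{01},Z_{12}^*\hat W_{02}Z_{12})$. The right regular representation is its conjugate by $(u\otimes u)Z=Z^*(u\otimes u)$.

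By (10) and its conjugate by $u\otimes u$, these two pairs are
$$(W_{01},\ \hat W'_{01}\hat W_{02}\hat W_{01})\qquad\text{and}\qquad(W_{02}W'_{01}W'_{02},\ \hat W'_{02}).$$
After conjugation by $\Sigma(u\otimes1)$ they become
$$(X^L,Y^L)=(W'_{02},\ \hat W_{02}\hat W_{01}\hat W'_{02}),\qquad(X^R,Y^R)=(W_{01}W_{02}W'_{01},\ \hat W'_{01}).$$
By (10), **all four of these unitaries commute with $W_{12}$**.

### The principal series

The $g_\xi$ are group-like. So are the $\hat g_\xi$, as one sees by applying (8) to $(\mathrm{id}\otimes\hat\Delta)W=W_{13}W_{12}$. Hence
$$\operatorname{Ad}(1\otimes g_\xi)W=W(g_\xi\otimes1),\qquad\operatorname{Ad}(1\otimes g_\xi)W'=(g_{-\xi}\otimes1)W',\tag{11}$$
and the same holds with hats. By (8), the first identity also holds for $\Gamma$. Thus $\{h,\hat h\}=1$ on $H$, and the Stone–von Neumann theorem gives $H=L^2(\mathfrak a)\otimes\mathcal P$.

The representation of $\mathbb D$ induced from the character $\hat g_{-\eta}$ is
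$$\big(W',\ \hat W(\hat g_{-\eta}\otimes1)\hat W'\big),$$
acting on $H$. By (11) it commutes with $\hat h$. Its fibre at $\hat h=\zeta$ is, by definition, $\pi_{\lambda,\zeta}$ with $\lambda=\eta+\zeta$.

To make the fibres explicit, put $\hat\Gamma=\Gamma_{21}^*$ and
$$X^\circ=\Gamma W',\qquad A^\circ=\operatorname{Ad}\big(e^{-\mathrm i(\hat h_1,\hat h_2)}\big)(\hat W\hat\Gamma^*),\qquad B^\circ=\hat\Gamma\hat W'.$$
By (8) and (11), these commute with $1\otimes h$ and $1\otimes\hat h$, so their second legs act on $\mathcal P$. Then
$$\pi_{\lambda,\zeta}=\big((g_{-\zeta}\otimes1)X^\circ,\ (\hat g_\zeta\otimes1)A^\circ(\hat g_{-\lambda}\otimes1)B^\circ\big).\tag{12}$$

Finally, define
$$Y^L_\infty=\hat W_{02}\hat\Gamma_{01}\hat W'_{02},\qquad X^R_\infty=W_{01}\Gamma_{02}W'_{01}.$$
By (11), the unitaries $X^L,Y_\infty^L,X_\infty^R,Y^R$ commute with $h_1$ and $\hat h_2$. Over $(h_1,\hat h_2)=(\eta,\zeta)$, the fibre of $(X^L,Y^L_\infty)$ is $\pi_{\eta+\zeta,\zeta}$, acting on the second copy of $\mathcal P$. The fibre of $(X_\infty^R,Y^R)$ acts on the first copy.

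By (8), $(X^L,Y_\infty^L)$ is a strong limit of conjugates of $(X^L,Y^L)$, so it is a representation. Since (12) is strongly continuous in the parameters, every $\pi_{\lambda,\zeta}$ is a representation.

## 7. Proof of Theorem A

Put $Q=1_{\mathfrak a_+}(p)$ on $H\otimes H$.

**Step 1: limits under free motion.** We claim that, strongly,
$$\Gamma_{12}^{-n}X^R\,\Gamma_{12}^n\,Q\to X^R_\infty Q,\qquad\Gamma_{12}^{-n}Y^L\,\Gamma_{12}^n\,Q\to Y^L_\infty Q.\tag{13}$$
With $\Theta=\Gamma^*W$ and $\Xi=W\Gamma^*$, we have
$$X^R=\Xi_{01}V\,\Xi_{01}^*X^R_\infty,\qquad V=\Gamma_{01}\Xi_{02}\Gamma_{01}^*,$$
$$Y^L=\Theta_{20}^*\tilde V^*\Theta_{20}Y^L_\infty,\qquad\tilde V=\Gamma_{20}^*\Theta_{10}\Gamma_{20}.$$
By (11), $\Xi_{01}$ and $\Theta_{20}$ commute with $h_1$ and $\hat h_2$. So it suffices to show that $(V-1)\Gamma_{12}^nQ\to0$ strongly, and likewise for $\tilde V$.

Use Proposition 2 to realize legs $0,2$ of $V$, and legs $0,1$ of $\tilde V$, on $\mathcal H$. Each operator then has the form $\prod_a\varphi_a((\alpha_{i_a},\tilde x)+y_a)$, with $y_a$ acting on the corresponding copies of $\mathcal F$ and
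$$\tilde x=\hat h_1-h_2\pm(h_0+\hat h_0).$$
The sign is $+$ for $V$ and $-$ for $\tilde V$. In both cases $\{p,\tilde x\}=1$ and $\tilde x$ commutes with $z$.

Let $\phi=Q\phi$, and apply (9) to the translates of $\tilde x$. It shows that each $(\alpha_i,\tilde x)$ tends to $-\infty$ in probability in the states $\Gamma_{12}^n\phi$. The spectral measure of $y_a$ in these states does not depend on $n$. Hence
$$\big(\varphi_a((\alpha_{i_a},\tilde x)+y_a)-1\big)\Gamma_{12}^n\phi\to0$$
for each $a$. Summing over $a$ proves (13).

**Step 2: intertwining.** By Theorem B, $\Omega^*=\lim W^{-n}\Gamma^nQ$. The regular representations commute with $W$. So (13) shows that the unitary $\Omega:H\otimes H\to Q(H\otimes H)$ carries them to $(X^L,Y^L_\infty)$ and $(X^R_\infty,Y^R)$.

Diagonalize $\lambda=h_1+\hat h_2$ and $\zeta=\hat h_2$. Then
$$Q(H\otimes H)=L^2(\Lambda)\otimes\mathcal P\otimes\mathcal P,\qquad\Lambda=\mathfrak a_+\times\mathfrak a,$$
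and the left regular representation becomes $\int^\oplus_\Lambda 1\otimes\pi_{\lambda,\zeta}$.

**Step 3: part 2.** Let $\mathcal L$ and $\mathcal R$ be the von Neumann algebras generated by the left and right regular representations. By Step 2,
$$\mathcal L\subseteq L^\infty(\Lambda)\bar\otimes1\bar\otimes B(\mathcal P),\qquad\mathcal R\subseteq L^\infty(\Lambda)\bar\otimes B(\mathcal P)\bar\otimes1 .$$
The two larger algebras are each other's commutants. So are $\mathcal L$ and $\mathcal R$, as for any locally compact quantum group [KV]. Both inclusions are therefore equalities.

In particular, the diagonal algebra is the centre of $\mathcal L$. By the theory of central decomposition [Di, §8.4], off a null set the $\pi_{\lambda,\zeta}$ generate $B(\mathcal P)$ and are pairwise disjoint.

**Step 4: part 1.** Let $\mathbf W$ be the left regular representation and $R_{\mathbb D}$ the unitary antipode. By [KV], the right regular representation is $(R_{\mathbb D}\otimes j)\mathbf W$. Here $j:\mathcal L\to\mathcal R$ is the anti-isomorphism given by the modular conjugation of $\mathcal L$. It fixes the centre pointwise.

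An automorphism of a type I algebra that fixes the centre pointwise is inner. So, after conjugating by a unitary in $\mathcal R$, we may assume that $j$ is fibrewise transposition $\top$. The right fibre is then $(R_{\mathbb D}\otimes\top)\pi_{\lambda,\zeta}$, which is by definition $\overline{\pi_{\lambda,\zeta}}$. Exchanging the two copies of $\mathcal P$ gives part 1.

**Step 5: part 3.** The representation $\pi=\int_\Lambda^\oplus\pi_\sigma\,d\sigma$ is contained in the regular representation. By Fell absorption, $\pi\otimes\pi$ is contained in a multiple of the regular representation. By part 2,
$$\pi\otimes\pi\simeq\int^\oplus_\Lambda\pi_\sigma\otimes1_{\mathcal M_\sigma}\,d\sigma,$$
with commutant $\int^\oplus_\Lambda1\otimes B(\mathcal M_\sigma)\,d\sigma$.

This commutant contains the diagonal algebra $L^\infty(\Lambda^2)$ of the decomposition $\pi\otimes\pi=\int^\oplus\pi_{\sigma'}\otimes\pi_{\sigma''}$. Diagonalize that algebra in each $\mathcal M_\sigma$. This expresses $\pi\otimes\pi$ as a direct integral, over triples $(\sigma,\sigma',\sigma'')$, of multiples of $\pi_\sigma$.

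Now disintegrate the measure over $(\sigma',\sigma'')$. Direct integral decompositions over a given diagonal algebra are unique almost everywhere. Hence almost every $\pi_{\sigma'}\otimes\pi_{\sigma''}$ is a direct integral of multiples of the $\pi_\sigma$. $\square$
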